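\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ww}{\mathsf{w}}

\title{Potential Automorphy for $\GL_2$ over Arbitrary Number Fields}
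\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two-dimensional Artin representations and two-dimensional mod $p$ Galois representations of an arbitrary number field are potentially automorphic.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $E$ be a number field with absolute Galois group $G_E$, and let $\rho$ be a continuous two-dimensional representation of $G_E$ over $\C$ or over $\overline{\FF}_p$. The strong Artin conjecture and the generalization of Serre's conjecture predict that $\rho$ is automorphic. When the image of $\rho$ is not solvable, the usual first step is to prove this over a finite extension of $E$ on which $\rho$ keeps its image. Taylor's method for doing so \cite{Tay} rests on automorphy lifting theorems, and hence on Shimura varieties, so it requires $E$ to be totally real or CM.

The same restriction is visible in the paper of Gan and Savin \cite{GS}, which was the starting point of this work. Their local correspondence for $G_2$ holds over every $p$-adic field. Its global counterpart, part (viii) of their Main Theorem, is confined to totally real fields, as are the Galois representations used in its proof. Here we remove the restriction on the base field from potential automorphy, for the group $\GL_2$ and representations with finite image.

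\subsection{\bf The main result}
No condition is placed on the signature of $E$ or on the parity of $\rho$.
\vskip 10pt

\noindent{\bf \underline{Main Theorem}}
\vskip 5pt

Let $E$ be any number field and $M/E$ a finite Galois extension. Let $\rho$ be either
\begin{itemize}
\item[(a)] an irreducible continuous representation $G_E\to \GL_2(\C)$, or
\item[(b)] a continuous representation $G_E\to\GL_2(\overline{\FF}_p)$; if $p=3$, assume that $\sqrt{-3}\in E$.
\end{itemize}
Then there exist a finite extension $E'/E$ and a cuspidal automorphic representation $\Pi$ of $\GL_2(\A_{E'})$ with the following properties:
\begin{itemize}
\item[(i)] $E'$ is linearly disjoint from $M$ over $E$, and $\rho(G_{E'})=\rho(G_E)$.
\item[(ii)] In case (a), $\Pi$ corresponds to $\rho|_{G_{E'}}$ at every place.
\item[(iii)] In case (b), $\Pi$ is cohomological for the trivial coefficient system. Moreover, $\rho|_{G_{E'}}$ has a lift $G_{E'}\to\GL_2(\overline{\Z}_p)$ whose Frobenius polynomials are the Hecke polynomials of $\Pi$ at almost all places.
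\item[(iv)] $\Pi$ has an automorphic base change to every finite extension of $E'$.
\end{itemize}
\vskip 5pt

In view of (iv), finitely many representations can be made automorphic over the same field $E'$.

\subsection{\bf Construction of $E'$}
We choose an odd modular representation $\rho_0$ of $G_\Q$ whose projective image contains that of $\rho$, and take for $E'$ a field on which the two projective representations agree. This step is short and is carried out in \S\ref{S:main}. The resulting field is in general neither totally real nor CM nor solvable, so almost all of the work lies in showing that $\rho_0$ stays automorphic over it.

For a cuspidal representation $\pi$ of $\GL_2(\A_F)$ and a finite extension $K/F$, let $\pi_K$ be the representation of $\GL_2(\A_K)$ obtained by restricting the local L-parameters of $\pi$. We say that $\pi_K$ is \emph{automorphic} if it is cuspidal or is induced from two unitary Hecke characters. The following case of base change suffices for us.

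\begin{thm}\label{T:sig}
Let $F$ be totally real. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A_F)$ which is unramified and tempered at all finite places, and holomorphic of parallel weight $1$ or $2$. If $\pi_K$ is automorphic for every totally real extension $K/F$, then it is automorphic for every finite extension $K/F$.
\end{thm}

\subsection{\bf Changing the signature}
We prove Theorem \ref{T:sig} by induction on $n=[K:F]$. Write each $\pi_v$ as a constituent of a principal series, and multiply the inducing characters to get two characters $\chi_1,\chi_2$ of $\A_F^\times$. These are not trivial on $F^\times$. We nevertheless insert them in the orbital integrals of a relative trace formula for $\GL_n\times\GL_n$, and proceed as follows.
\begin{itemize}
\item The geometric side is a sum, over \'etale algebras $K$ of degree $n$, of the Whittaker series of $\pi_K$. A partial Fourier transform acts on it as the Weyl element of $\GL_2(K)$ (\S\ref{S:orb}).
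\item Base change in degrees less than $n$ converts this sum into a product of two Kuznetsov formulas (\S\ref{S:desc}). It therefore has a spectral expansion, whose terms involve the Euler products $L(s,\pi\times\sigma\times\tau)$ with $\sigma,\tau$ cuspidal on $\GL_n$.
\item If the test function is supported on split tori at infinity, only totally real algebras occur, and the geometric side is invariant under the Fourier transform. Hecke operators then give a functional equation for each pair $(\sigma,\tau)$. It applies to other test functions as well, up to poles which are all killed by one differential operator (\S\ref{S:spec}).
\item Returning to the geometric side, we isolate a field $K$ of any signature (\S\ref{S:sig}). A converse theorem for $\GL_2$ (Appendix B) removes the differential operator.
\end{itemize}

\subsection{\bf Earlier work and some remarks}
\begin{itemize}
\item The Main Theorem falls short of the conjectures of Artin and Serre. The extension $E'/E$ is in general not Galois, and we are unable to descend along it. Nor do we obtain the potential automorphy of a given $p$-adic representation of $G_E$.

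\item Solvable Galois base change and the solvable case of (a) are due to Langlands \cite{La} and Tunnell \cite{Tu}. Our arithmetic inputs are the two theorems of Dieulefait \cite{Di} and Pilloni--Stroh \cite{PS} over totally real fields, which are stated in \S\ref{S:main}. The recent modularity theorems \cite{CN,OAI} concern CM fields. A different approach to non-solvable base change through trace formulas was proposed by Getz \cite{Ge}.

\item Proofs of Artin's holomorphy conjecture are announced in \cite{AH}. We do not use them.

\item Our orbital integrals are the split form of those of Jacquet--Rallis \cite{JR} and Liu \cite{Liu}. The action of the Weil representation on such integrals was exploited by W.~Zhang \cite{Zh} and Beuzart-Plessis \cite{BP}, and is related to Yun's functional equation \cite{Yun}. The use of partial Fourier transforms to lower the rank of a Kloosterman integral is due to Jacquet \cite{Ja2}. The idea of trading L-functions of degree $n$ fields against L-functions on $\GL_n$ goes back to Jacquet--Zagier \cite{JZ}.

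\item Appendix B is in the spirit of Booker's work \cite{Bo} on converse theorems with poles. In \S\ref{S:main} we use the good dihedral primes of Khare--Wintenberger \cite{KW}, in the manner of Wiese \cite{Wi}, together with the classical field crossing argument.
\end{itemize}

\section{\bf Orbital Integrals}\label{S:orb}

Until the end of \S\ref{S:sig}, $F$ and $\pi$ are as in Theorem \ref{T:sig}. We write $\A=\A_F$ and fix a nontrivial character $\psi$ of $F\backslash\A$. At a finite place $v$, let $\chi_{1,v},\chi_{2,v}$ be unramified characters inducing $\pi_v$. At a real place, let $(\chi_{1,v},\chi_{2,v})$ be $(1,\mathrm{sgn})$ in weight $1$ and $(|\cdot|^{1/2},|\cdot|^{-1/2})$ in weight $2$. Put
\[ \chi_j=\prod_v\chi_{j,v},\qquad \nu_j=\chi_j|\cdot|^{1/2},\qquad \nu_j'=\chi_j^{-1}|\cdot|^{1/2}. \]
The only global property of these characters that we have is that $\omega=\chi_1\chi_2$ is trivial on $F^\times$.

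\subsection{\bf Two spaces}
Let $G_r=\GL_r$. Let $X_r$ be the variety of tuples $(g_1,g_2,\ell_1,\ell_2)$ with $g_i\in G_r$ and $\ell_j$ row vectors. Let $Y_r$ be the variety of tuples $(g_1,g_2,b_1,b_2)$ with $b_j$ column vectors. An element $x=(x_1,x_2)\in G_r^2$ acts on the right by
\[ g_i\mapsto x_1^{-1}g_ix_2^{-\top},\qquad \ell_j\mapsto \ell_jx_j,\qquad b_j\mapsto x_j^{-1}b_j. \]
The matrices $A_1=g_1g_2^{-1}$ and $A_2=g_1^\top g_2^{-\top}$ have the same characteristic polynomial $P$. Define
\[
\begin{array}{llll}
\Delta_j=\det(\ell_jA_j^k)_{0\le k<r}, & m_k=\ell_1A_1^kg_2\ell_2^\top, & \kappa=\nu_1(\Delta_1)\nu_2(\Delta_2) & \text{on }X_r,\\[3pt]
\Delta_j=\det(A_j^kb_j)_{0\le k<r}, & m_k=b_2^\top g_2^{-1}A_1^kb_1, & \kappa=\nu_1'(\Delta_1)\nu_2'(\Delta_2) & \text{on }Y_r.
\end{array}
\]
The polynomial $P$ and the $m_k$ are invariant, and so is
\[ R=\det(m_{k+l})_{0\le k,l<r}=\Delta_1\Delta_2(\det g_2)^{\pm1}. \]
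A point is \emph{regular} if $R\neq0$, and \emph{separable} if $P$ is separable. The map $(P,m_0,\dots,m_{r-1})$ makes the regular locus a $G_r^2$-torsor over the affine variety $B_r=\{P(0)R\ne0\}$. The torsor is trivial, even over $\Z$: take $g_2=1$, a companion matrix for $g_1$, and its standard cyclic vector for $\ell_1$ or $b_1$.

For a Schwartz function $\phi$ and a regular point $z$, local or adelic, set
\[ O(\phi,z)=\int_{G_r^2}\phi(zx)\,\kappa(zx)\,dx. \]
This depends only on the orbit of $z$. The Fourier transform of a function $\phi$ on $X_r$ is the function
\[ \hat\phi(g_1,g_2,b_1,b_2)=\iint\phi(g_1,g_2,\ell_1,\ell_2)\,\psi(-\ell_1b_1-\ell_2b_2)\,d\ell_1d\ell_2 \]
on $Y_r$, taken with self-dual measures.

Suppose that $P$ is separable, and let $K$ be the \'etale algebra generated by a root $\alpha$ of $P$. There is a unique $\xi\in K$ with $m_k=\tr(\alpha^k\xi)$ for all $k$, and $R=\mathrm{disc}(P)\,\Nm\xi$. The regular orbits over $P$ are thus indexed by $\xi\in K^\times$. We write $O(\phi;P,\xi)$ for the corresponding integrals.

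\subsection{\bf Whittaker functions}
Let $v$ be a place of $F$ and $K$ an \'etale $F_v$-algebra. Write $d(\xi)=\diag(\xi,1)$, and let $\ww\in\SL_2$ be the Weyl element. The Weil representation attaches to $\Phi\in\mathcal S(K^2)$ a Whittaker function $W_\Phi$ on $\GL_2(K)$, relative to $\psi\circ\tr$, such that
\begin{align*}
W_\Phi(d(\xi))&=\int_{K^\times}\Phi(u,\xi/u)\,\nu_1(\Nm u)\,\nu_2(\Nm(\xi/u))\,d^\times u,\\
W_\Phi(d(\xi)\ww)&=\omega(\Nm\xi)\int_{K^\times}\hat\Phi(u,\xi/u)\,\nu'_1(\Nm u)\,\nu'_2(\Nm(\xi/u))\,d^\times u;
\end{align*}
see \cite[\S\S3, 5, 6]{JL}. The $W_\Phi$ make up the Whittaker model of $\pi_K$, except at a real place in weight $2$.

In that case, suppose first that $K$ is $\R$ or $\C$. The $W_\Phi$ then form a reducible principal series containing $\pi_K$ with codimension one. The function
\[ W_\Phi(d(\xi))=\int_K\Phi(u,\xi/u)\,du \]
is continuous on $K$, and its value at $0$ is the invariant functional whose kernel is $\pi_K$. Hence, for any \'etale $K$, the function $W_\Phi$ belongs to $\pi_K$ if and only if $W_\Phi(d(\xi))$ vanishes on $\Nm\xi=0$. The same holds with $W_\Phi(d(\xi)\ww)$ in place of $W_\Phi(d(\xi))$.

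\begin{lemma}\label{L:weil}
Let $P$ be separable over $F_v$ with $P(0)\ne0$, and let $\phi\in\mathcal S(X_r(F_v))$. There is $\Phi\in\mathcal S(K^2)$, depending continuously on $P$, such that
\[ O(\phi;P,\xi)=W_\Phi(d(\xi)),\qquad O(\hat\phi;P,\xi)=c_v\,\omega(\Nm\xi)^{-1}W_\Phi(d(\xi)\ww). \]
The constant $c_v\neq0$ depends only on $P$, and $\prod_vc_v=1$ if $P$ is defined over $F$. If $v$ is finite, every $W_\Phi$ arises from some $\phi$.
\end{lemma}

\begin{proof}
Fix $(g_1,g_2)$ with polynomial $P$. Choose a row vector $\ell_0$ and a column vector $b_0$ with $\ell_0A_1^kb_0=\tr(\alpha^k)$ for all $k$. Let $K$ act through $A_1$, and introduce coordinates $u_j,u_j^*\in K$ by
\[ \ell_1=\ell_0u_1,\quad g_2\ell_2^\top=u_2b_0,\quad b_1=u_1^*b_0,\quad b_2^\top g_2^{-1}=\ell_0u_2^*. \]
Then $\ell_jb_j=\tr(u_ju_j^*)$, and $\xi$ equals $u_1u_2$ on $X_r$ and $u_1^*u_2^*$ on $Y_r$. The stabilizer $K^\times$ of $(g_1,g_2)$ acts by $(u_1,u_2)\mapsto(u_1u,u_2/u)$. Moreover $\Delta_j=\delta_j\Nm u_j$ on $X_r$ and $\Delta_j=\delta_j^*\Nm u_j^*$ on $Y_r$, where $\delta_j\delta_j^*=\mathrm{disc}(P)$.

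Integrating first over $K^\times\backslash G_r^2$, by means of a smooth cutoff function of moderate growth, gives both formulas. The constant $c_v$ is $\omega(\mathrm{disc}\,P)^{-1}$ times powers of $|\delta_j|$ and $|\delta_j^*|$. The remaining assertions hold because, near the fibre over $P$, the space $X_r(F_v)$ is equivariantly the product of that fibre with a neighborhood of $P$.
\end{proof}

We call $\phi$ \emph{admissible} if $W_\Phi$ belongs to $\pi_K$ for every separable $P$. This is automatic except at real places in weight $2$. There it means that $O(\phi;P,\xi)$, or equivalently $O(\hat\phi;P,\xi)$, extends continuously by zero to $R=0$ over the separable polynomials. In particular, every element of $C_c^\infty(X_r^\reg(F_v))$ is admissible.

\subsection{\bf Voronoi summation}
For an \'etale $F$-algebra $K$ and an adelic Whittaker function $W$ of $\pi_K$, put
\begin{equation}\label{E:D}
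\lambda(W)=\sum_{\xi\in K^\times}W(d(\xi)),\qquad \lambda'(W)=\lambda(\ww W),\qquad D=\lambda-\lambda'.
\end{equation}
Let $\phi=\otimes\phi_v$ be admissible on $X_r(\A)$, and let $P$ be separable over $F$. Lemma \ref{L:weil} provides a vector $W_{\phi,P}\in\pi_K$, spherical at almost all places, such that
\begin{equation}\label{E:vor}
\sum_{\xi\in K^\times}O(\phi;P,\xi)-\sum_{\xi\in K^\times}O(\hat\phi;P,\xi)=D(W_{\phi,P}).
\end{equation}

\begin{lemma}\label{L:vor}
Suppose that $\pi_{K'}$ is automorphic for each field factor $K'$ of $K$. Suppose that $O(\phi_v;P,\cdot)$ has compact support in $K_v^\times$ for some finite $v$, and that the same holds for $\hat\phi_{v'}$ at some finite $v'$. Then \eqref{E:vor} is zero.
\end{lemma}

\begin{proof}
Let $\varphi$ be the automorphic form on $\GL_2(\A_K)$ with Whittaker function $W_{\phi,P}$. The support conditions kill the degenerate terms in the Fourier expansions of $\varphi(1)$ and $\varphi(\ww)$. So \eqref{E:vor} equals $\varphi(1)-\varphi(\ww)=0$.
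\end{proof}

\section{\bf Descent to Kloosterman Integrals}\label{S:desc}

Fix $n\geq2$. Let $G=G_n$, let $N$ be its upper unipotent subgroup, and let $\ee=(0,\dots,0,1)$ in any dimension. A \emph{test function} is a factorizable function
\[ \phi=f_1\otimes f_2\otimes\Phi_1\otimes\Phi_2,\qquad f_i\in C_c^\infty(G(\A)),\quad\Phi_j\in\mathcal S(\A^n), \]
on $X_n(\A)$. Let $J(\phi)$ be the sum of $O(\phi,z)$ over the regular orbits in $X_n(F)$.

Put $\psi_1=\psi$ and $\psi_2=\psi^{-1}$, and regard these as generic characters of $N(\A)$ in the usual way. For $x\in G(\A)^2$, define
\begin{gather*}
\Theta(x)=\prod_{j=1,2}\Phi_j(\ee x_j)\,\nu_j(\det x_j),\\
W_i(x)=\int_{(N(F)\backslash N(\A))^2}\sum_{\gamma\in G(F)}f_i(x_1^{-1}u_1\gamma u_2^\top x_2^{-\top})\,\psi_i(u_1u_2)\,du_1du_2,\\
\Lambda(\phi)=\int_{(N(\A)\backslash G(\A))^2}W_1(x)W_2(x)\Theta(x)\,dx.
\end{gather*}
We shall prove that $J(\phi)=\Lambda(\phi)$ for suitable $\phi$. Haar measures are chosen compatibly with the Iwasawa decompositions below. A constant depending only on $n$ and $F$ would do no harm.

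\subsection{\bf A local test function}\label{SS:hankel}
We exclude degenerate terms by a condition at one finite place. Consider the $n\times n$ Hankel matrices
\[ H_1=\Big(\frac1{k+l}\Big),\qquad H_2=\Big(\frac{(-1)^{k+l}}{k+l}\Big). \]
Let $H_{i,r}$ be their upper left $r\times r$ blocks, and put $z_r=(H_{1,r}^{-1},H_{2,r}^{-1},\ee,\ee)\in X_r(\Q)$. Call a point of $X_r$ \emph{good} if it is regular and separable and the two numbers $s_i=\ell_1g_i\ell_2^\top$ are nonzero.

Each $z_r$ is good. Indeed, the $H_{i,r}$ are positive definite, so $s_i\neq0$. The Cauchy matrix $H=H_{1,r}$ is totally positive. With $\epsilon=\diag((-1)^k)$, so is $\epsilon H^{-1}\epsilon$, and hence so is $\epsilon A_j\epsilon=(\epsilon H^{-1}\epsilon)H$. By the theorem of Gantmacher--Krein \cite{GK}, a totally positive matrix has simple eigenvalues and its eigenvectors have nonzero last coordinate. Thus $z_r$ is separable and regular.

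Let $v$ be a finite place at which $\psi$ is unramified, of residue characteristic larger than $2n+1$ and such that every $z_r$ reduces to a good point. Let $\varpi$ be a uniformizer and $\KK_1=1+\varpi M_n(\OO_v)$. Let $H_i^+$ be the Hankel matrix obtained from $H_i$ on replacing $l$ by $l+1$, and put $C_i=H_i^{-1}H_i^+$. For $l<n$, the $l$-th column of $C_i$ is the $(l+1)$-st basis vector. So $C_1-C_2$ vanishes outside its last column, which we call $c$. Define
\begin{align*}
f_i(g)&=\psi_i\big(\varpi^{-2}\tr(H_i^+(g-H_i^{-1}))\big) &&\text{for } g\equiv H_i^{-1}\bmod\varpi,\\
\Phi_j(\ell)&=\psi\big(\varpi^{-2}(\ell-\ee)c\big) &&\text{for }\ell\equiv\ee\bmod\varpi,
\end{align*}
and extend by zero. We call the resulting $\phi_v$ the \emph{Hankel function}. For $k\in\KK_1$ one has
\[ f_i(kg)=f_i(gk^\top)=\theta_i(k)f_i(g),\qquad\theta_i(k)=\psi_i\big(\varpi^{-2}\tr(C_i(k-1))\big). \]
On $N\cap\KK_1$ this character is $\psi_i(\varpi^{-2}\sum_l k_{l,l+1})$. By the choice of $c$, the function $\phi_v$ is invariant under $\KK_1^2$. Since $z_n$ is regular modulo $\varpi$, it follows that
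\begin{equation}\label{E:nonzero}
O(\phi_v,z)\ne0\quad\text{for all } z\equiv z_n\bmod\varpi.
\end{equation}

\begin{prop}\label{P:desc}
Assume that $\pi_K$ is automorphic whenever $[K:F]<n$. Let $\phi$ be an admissible test function whose component at some place $v_1$ is the Hankel function. Then $J(\phi)=\Lambda(\phi)$, and both sides converge absolutely.
\end{prop}

\subsection{\bf Intermediate functions}
Let $0\le r<n$. Let $U_r$ be the unipotent radical of the upper parabolic subgroup with Levi factor $G_r\times T_r$, where $T_r$ is the diagonal torus in the last $n-r$ coordinates. A row vector $\ell$ of length $r$ gives the homomorphism
\[ \langle\ell,u\rangle=\sum_{k\le r}\ell_ku_{k,r+1}+\sum_{k>r}u_{k,k+1} \]
on $U_r$. For $t=(t_1,t_2)\in T_r(F)^2$, $z=(g_1,g_2,\ell_1,\ell_2)\in X_r$ and $x\in G^2$, put
\[ f_i^r(x;z,t)=\int_{U_r^2}f_i\big(x_1^{-1}u_1\,\diag(g_i,t_i)\,u_2^\top x_2^{-\top}\big)\,\psi_i(\langle\ell_1,u_1\rangle+\langle\ell_2,u_2\rangle)\,du_1du_2. \]
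Let $\KK$ be the standard maximal compact subgroup and $\delta$ the modulus character of the parabolic subgroup. Define
\[ \phi^r_t(z)=|\det g_1g_2|^{-(n-r)/2}\int_{T_r^2\times\KK^2}(f_1^rf_2^r)(ak;z,t)\,\Theta(ak)\,\delta(a_1a_2)^{-1}\,da\,dk. \]
These definitions make sense locally and adelically. We set $\phi^n=\phi$.

For $y\in G_r^2$ one has $f_i^r(yx;z,t)=\delta(y_1y_2)f_i^r(x;zy,t)$. The Iwasawa decomposition therefore gives
\begin{equation}\label{E:unfold}
O(\phi_t^r,z)=\kappa(z)\,|\det g_1g_2|^{-(n-r)/2}\int_{(U_r\backslash G)^2}(f_1^rf_2^r)(x;z,t)\,\Theta(x)\,dx.
\end{equation}
This also holds for $r=n$ and $\ell_1=\ell_2=\ee$, with $U_n=1$.

\begin{lemma}\label{L:conv}
Each $\phi^r_t$ is a Schwartz function on $X_r(\A)$. The sum
\[ S_r=\sum_{t\in T_r(F)^2}\ \sum_{z\in B_r(F)}O(\phi_t^r,z) \]
converges absolutely, together with the integrals in \eqref{E:unfold}.
\end{lemma}

\begin{proof}
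We use the height $\prod_v\max(1,|y_1|_v,\dots,|y_d|_v)$ on $\A^d$, and the induced heights on affine varieties. Suppose that $r<n$. In \eqref{E:unfold}, write $x_j=\diag(y_j,a_j)k_j$, and put $zy=(g_1',g_2',\ell_1',\ell_2')$ and $t_i'=a_1^{-1}t_ia_2^{-1}$. Let $h$ be the height of the tuple
\[ \big(\ell_j'/a_{j,r+1},\ a_{j,r+1}/a_{j,r+2},\ \dots,\ a_{j,n-1}/a_{j,n},\ a_{j,n}\big)_{j=1,2}. \]
Up to modulus characters, $f_i^r$ is the integral of a translate of $f_i$ by $\KK^2$, evaluated at $u_1\diag(g_i',t_i')u_2^\top$, against a character of $U_r^2$. The coordinates of that character are the entries of the above tuple other than the $a_{j,n}$. The smoothness of the $f_i$ and the decay of the $\Phi_j$ therefore give a factor $h^{-A}$, for any $A$. In what remains, $u_1\diag(g'_i,t_i')u_2^\top$ is confined to a compact subset of $G(\A)$.

Call a quantity \emph{small} if its height is bounded by a fixed polynomial in $h$. It suffices to show that all variables are small. The coordinates of $a_j$ and $\ell_j'$ are monomials in the above tuple, so they are small. The products $\prod_{k\geq l}t'_{i,k}$ are lower right minors of a matrix in a compact set, so they are bounded. Thus the numbers $\prod_{k\ge l}t_{i,k}\in F^\times$ are small, and by the product formula so are their inverses.

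It follows that $t_i^{\pm1}$, $t_i'^{\pm1}$ and $a_j^{\pm1}$ are small, and then that $u_j$ and $g_i'^{\pm1}$ are small. So $zy$ is small in $X_r(\A)$. As $R(zy)=R(z)$ lies in $F^\times$, its inverse is small too. Hence $zy$ is small in $X_r^\reg\cong B_r\times G_r^2$, which proves the convergence. For $r=n$, only this last step is needed.

The same estimates at a single place, with $t$ fixed, apply to all derivatives and show that $\phi^r_{t,v}$ is a Schwartz function. At almost all places they force $a_j$ to be a unit and $u_j$ and $z$ to be integral. There $\phi^r_{t,v}$ is the characteristic function of $X_r(\OO_v)$.
\end{proof}

\begin{lemma}\label{L:supp}
For $1\le r\le n$, the function $\phi^r_{t,v_1}$ is supported on good points. Moreover $S_0=\Lambda(\phi)$.
\end{lemma}

\begin{proof}
We work at $v_1$. The case $r=n$ is clear. Let $1\le r<n$ and suppose that $(f_1^rf_2^r)(x;z,t)\Theta(x)\neq0$. We claim that
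\[ x_j\in U_r\,\diag(y_j,a_j)\,\KK_1\quad\text{with}\quad \ell_jy_j\in F_v^\times(\ee+\varpi\OO_v^r). \]
Suppose that $x_j\in U_m\diag(y,a)\KK_1$ for some $m\geq r$, with $y\in G_m$ and $a\in T_m$. For $m=n-1$ this follows from $\Phi_j(\ee x_j)\ne0$. As a function of $x_j$, $f_1^r$ transforms under $U_r$ on the left by $\psi(\langle\ell_j,\cdot\rangle)$, and under $\KK_1$ on the right by $\theta_1^{-1}$. Compare these two rules on the elements of $N\cap\KK_1$ with off-diagonal entries only in column $m+1$. We find that $\ell y$ is a nonzero multiple of a vector congruent to $\ee$, where $\ell=\ee$ if $m>r$ and $\ell=\ell_j$ if $m=r$. In the first case we may replace $m$ by $m-1$, and in the second we have the claim.

By the support of $f_i$, some matrix $u_1\diag(y_1^{-1}g_iy_2^{-\top},*)u_2^\top$ with $u_j\in U_r$ is congruent to $H_i^{-1}$. Taking the upper left block of its inverse gives $y_1^{-1}g_iy_2^{-\top}\equiv H_{i,r}^{-1}$. So, after rescaling its two vectors, $zy$ is congruent to $z_r$. Hence $z$ is good.

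The same induction applies to the function $W_1$. It shows that $W_1(x)\Theta(x)\ne0$ forces $x_j\in NT_0\KK_1$ at $v_1$. Every matrix congruent to $H_i^{-1}$ lies in the open cell $NT_0N^\top$. So only the elements $\gamma$ of this cell contribute to $\Lambda(\phi)$, and their contribution to $W_i$ is $\sum_{t_i}f_i^0$. This gives $\Lambda(\phi)=S_0$.
\end{proof}

\subsection{\bf Proof of Proposition \ref{P:desc}}
Since $S_n=J(\phi)$, it remains to show that $S_{r+1}=S_r$ for $0\le r<n$. We show at the same time, by descending induction, that the $\phi_t^r$ are admissible.

Write $u(b)=\left(\begin{smallmatrix}1_r&b\\0&1\end{smallmatrix}\right)$. A regular orbit in $X_{r+1}$ with $s_1s_2\neq0$ contains a point
\[ z=\big(u(b_1)\diag(g_1,s_1)u(b_2)^\top,\ \diag(g_2,s_2),\ \ee,\ \ee\big). \]
The orbit of $z'=(g_1,g_2,b_1,b_2)\in Y_r$ is uniquely determined by it. Row reduction gives
\begin{equation}\label{E:delta}
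\Delta_1(z)=\pm\frac{s_1^r}{\det g_2}\Delta_2(z'),\qquad \Delta_2(z)=\pm\frac{s_1^r}{\det g_2}\Delta_1(z'),
\end{equation}
with the same sign in both formulas. So these orbits are in bijection with the pairs consisting of $s=(s_1,s_2)$ and a regular orbit in $Y_r$. By \eqref{E:delta}, $\kappa(z)/\kappa(z')$ is a value of $\omega$ times an absolute value. It is therefore $1$ at $F$-rational points.

Put $t'=(s,t)\in T_r(F)^2$. Since $U_r=U_{r+1}\rtimes\{u(b)\}$, the function $f_i^r(x;\cdot,t')$ of $(\ell_1,\ell_2)$ is the $\psi_i$-Fourier transform of
\[ (\beta_1,\beta_2)\longmapsto f_i^{r+1}\ \text{ evaluated at }\ u(\beta_1)\diag(g_i,s_i)u(\beta_2)^\top\text{ and }\ell_1=\ell_2=\ee. \]
As $\psi_2=\psi_1^{-1}$, the Fourier transform of the product $f_1^rf_2^r$, evaluated at $z'$, is
\[ \int_{(U_{r+1}\backslash U_r)^2}(f_1^{r+1}f_2^{r+1})(ux;z,t)\,du. \]
Integrating against $\Theta$ and using \eqref{E:unfold}, we obtain, for rational $z$,
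\begin{equation}\label{E:step}
O(\phi_t^{r+1},z)=O(\widehat{\phi^r_{t'}},z').
\end{equation}
Locally, \eqref{E:step} holds up to a nonzero factor. At a real place in weight $2$, this factor extends to a continuous nonzero function of the invariants across $R=0$.

At such a place, let $P$ and $P'$ be the polynomials of $z$ and $z'$. The admissibility of $\phi_t^{r+1}$ shows that $O(\widehat{\phi^r_{t'}};P',\xi')$ vanishes on $\Nm\xi'=0$ wherever $P$ and $P'$ are both separable. The discriminant of $P$ is a polynomial in $\xi'$, and at $\xi'=0$ one has $P(T)=P'(T)(T-s_1/s_2)$. So if $P'(s_1/s_2)\neq0$, then $P$ is separable on a dense subset of each linear component of $\Nm\xi'=0$. By continuity in $(P',\xi')$, the function $\phi^r_{t'}$ is admissible.

By Lemma \ref{L:supp}, only good orbits contribute to $S_{r+1}$. Hence \eqref{E:step} gives
\[ S_{r+1}=\sum_{t'}\sum_{z'}O(\widehat{\phi^r_{t'}},z'). \]
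For $r=0$ this is $S_0$. For $r>0$, only separable $P'$ contribute to this sum or to $S_r$, because the Fourier transform does not change $(g_1,g_2)$. At $v_1$, the orbital integrals of $\phi^r_{t'}$ vanish for small $|R|$ by Lemma \ref{L:supp}. So do those of its Fourier transform, by the local form of \eqref{E:step}. Since $r<n$, Lemma \ref{L:vor} applies to every pair $(t',P')$ and gives $S_{r+1}=S_r$. \qed

\subsection{\bf The dual identity}
Define a test function $\phi^\vee$ by
\[ \phi^\vee(g_1,g_2,\ell_1,\ell_2)=\hat\phi(g_1^{-\top},g_2^{-\top},\ell_1^\top,\ell_2^\top). \]
Let $J^\vee$ and $\Lambda^\vee$ be defined like $J$ and $\Lambda$, with $\pi^\vee$ and $\chi_j^{-1}$ in place of $\pi$ and $\chi_j$. The above isomorphism $Y_n\cong X_n$ multiplies $\Delta_1$ and $\Delta_2$ by the same factor $\pm(\det A_1)^{1-n}$. So $J^\vee(\phi^\vee)$ is the sum of the regular rational orbital integrals of $\hat\phi$, and $\phi^\vee$ is admissible when $\phi$ is. Proposition \ref{P:desc} and \eqref{E:vor} now give:

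\begin{cor}\label{C:geom}
Assume that $\pi_K$ is automorphic whenever $[K:F]<n$. Let $\phi$ be admissible, and suppose that $\phi_{v_1}$ and $\phi^\vee_{v_2}$ are Hankel functions for two places $v_1\ne v_2$. Then
\[ \Lambda(\phi)-\Lambda^\vee(\phi^\vee)=\sum_PD(W_{\phi,P}), \]
where the sum is over finitely many separable polynomials $P$ of degree $n$.
\end{cor}

The sum is finite because $f_1$ and $f_2$ have compact support.

\section{\bf The Spectral Side}\label{S:spec}

We keep the assumptions of Corollary \ref{C:geom} and fix a third finite place $v_3$. Let $\theta$ be an irreducible cuspidal character of $\GL_n$ over its residue field, inflated to $G(\OO_{v_3})$ and extended by zero. We require that
\[ \phi_{v_3}=\theta\otimes\bar\theta\otimes1_{\OO^n}\otimes1_{\OO^n}. \]
Then $f_1$ and $f_2$ act on $L^2(G(F)\backslash G(\A))$ with cuspidal image. A test function satisfying our three conditions at $v_1,v_2,v_3$ will be called \emph{adapted}.

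\subsection{\bf The expansion}
Let $\sigma$ and $\tau$ run over the cuspidal representations of $G(\A)$ with central character trivial on $\R_{>0}$, and write $\sigma_s=\sigma|\det|^s$. Let $\delta_\sigma$ be the distribution vector of $\sigma\hat\otimes\sigma$ defined by the Petersson product. It is fixed by all pairs $(g,g^{-\top})$. Put $T_\sigma(f)=(\sigma(f)\otimes1)\delta_\sigma$, which is a smooth vector, and define $T_{\sigma_s}(f)$ in the same way. With $dy$ suitably normalized,
\[ \sum_{\gamma\in G(F)}f_1(x_1^{-1}\gamma x_2^{-\top})=\sum_\sigma\int_\R T_{\sigma_{iy}}(f_1)(x_1,x_2)\,dy, \]
and likewise for $f_2$. The integrand is entire in $y$, and the contour may be shifted.

For vectors in $\sigma_{iy}$ and $\tau_s$ with Whittaker functions $W$ and $W'$, consider the Rankin--Selberg integrals
\[ Z_j(W,W',\Phi)=\int_{N(\A)\backslash G(\A)}W(g)W'(g)\Phi(\ee g)\,\nu_j(\det g)\,dg. \]
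They are Euler products, whether or not $\nu_j$ is automorphic. Set
\[ M(s,\phi)=(Z_1\otimes Z_2)\big(T_{\sigma_{iy}}(f_1)\otimes T_{\tau_s}(f_2)\otimes\Phi_1\otimes\Phi_2\big), \]
where $Z_j$ is applied to the $j$-th factors. Let $M^\vee(s,\phi)$ be the same expression formed with the dual integrals, in which the cusp forms are composed with $g\mapsto g^{-\top}$ and $(\Phi_j,\nu_j)$ is replaced by $(\hat\Phi_j,\nu_j')$.

Fix a large $c$. On $\mathrm{Re}\,s=c$, the usual estimate for Whittaker functions bounds $Z_j$ by Sobolev norms of the two cusp forms, uniformly in $\sigma,\tau,y$ and $s$. The Sobolev norms of the vectors $T(f_i)$ are summable over the cuspidal spectrum. Hence, up to a common constant,
\begin{equation}\label{E:spec}
\Lambda(\phi)=\sum_{\sigma,\tau}\int_\R\int_{(c)}M(s,\phi)\,ds\,dy,\qquad\Lambda^\vee(\phi^\vee)=\sum_{\sigma,\tau}\int_\R\int_{(-c)}M^\vee(s,\phi)\,ds\,dy,
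\end{equation}
with absolute convergence.

Both $M$ and $M^\vee$ are products over places. Let $B_s(\phi_\infty)=\prod_{v|\infty}B_s(\phi_v)$ be the archimedean factor of $M(s,\phi)$. By \cite{Ja1}, the archimedean Rankin--Selberg integrals are meromorphic families of continuous functionals, are bounded at infinity in vertical strips, and satisfy the local functional equation. So the archimedean factor of $M^\vee(s,\phi)$ is $B_s(\phi_\infty)$ times a meromorphic function independent of $\phi$. If $\phi$ and $\phi'$ agree at all finite places, we therefore have
\begin{equation}\label{E:ratio}
M(s,\phi')B_s(\phi_\infty)=M(s,\phi)B_s(\phi'_\infty),\qquad M^\vee(s,\phi')B_s(\phi_\infty)=M^\vee(s,\phi)B_s(\phi'_\infty).
\end{equation}

\subsection{\bf Totally real test functions}
Let $\Omega\subset X_n^\reg(\R)$ be the open set on which $P$ has $n$ distinct real roots.

\begin{prop}\label{P:FE}
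Let $\phi$ be adapted, with compact support in $\Omega$ at every real place. For all $\sigma,\tau,y$, the functions $M(s,\phi)$ and $M^\vee(s,\phi)$ continue to the same entire function, which decreases rapidly in vertical strips.
\end{prop}

\begin{proof}
Every algebra occurring in Corollary \ref{C:geom} is totally real. The hypothesis of Theorem \ref{T:sig} and Lemma \ref{L:vor}, applied with the places $v_1$ and $v_2$, show that the two sums in \eqref{E:spec} are equal.

They remain equal if the $f_i$ are convolved with spherical Hecke operators outside a finite set of places, or translated by the central subgroup $\R_{>0}$. Combine each spherical double coset with the central translation that brings $|\det|$ back to $1$. The resulting operators act on $\sigma_{iy}$ and $\tau_s$ by scalars independent of $y$ and $s$. Strong multiplicity one and the Stone--Weierstrass theorem then give the equality for each pair $(\sigma,\tau)$.

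Central translations of $f_1$ now separate the values of $y$. Central translations of $f_2$ give
\[ \int_{(c)}M(s,\phi)\,u^s\,ds=\int_{(-c)}M^\vee(s,\phi)\,u^s\,ds\qquad(u>0). \]
Since $c$ may be increased at will, this function of $u$ and its derivatives decrease rapidly at $0$ and at $\infty$. Its Mellin transform is the required continuation.
\end{proof}

\subsection{\bf Other test functions}
At a real place $v$, denote by $(\mu_k)$ and $(\mu_l')$ the coordinates of an infinitesimal character of $G\times G$. Let $\mathcal Z$ be the element of the center of the enveloping algebra of $G(F_\infty)^2$ corresponding to the symmetric polynomial
\begin{equation}\label{E:Z}
\prod_{v|\infty}\ \prod_{k,k',l,l'}\ \prod_{m\in\Z,\ |m|\le2c+4}(\mu_k+\mu_{k'}+\mu'_l+\mu'_{l'}-m)^{4n^2}.
\end{equation}
It acts on $f_1\otimes f_2$, so it is a $G^2$-invariant differential operator on $X_n(F_\infty)$. It multiplies $M$ and $M^\vee$ by the value $\mathcal Z(s)$ of \eqref{E:Z} on $\sigma_{iy}\otimes\tau_s$.

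\begin{prop}\label{P:torsion}
Let $\phi'$ be adapted, with $\phi'_\infty\in C_c^\infty(X_n^\reg(F_\infty))$. Then
\[ \sum_PD(W_{\mathcal Z\phi',P})=0. \]
\end{prop}

\begin{proof}
Fix $\sigma,\tau,y$. At a real place $v$, let $(\mu_k)$ and $(\mu'_l)$ be the infinitesimal characters of $\sigma_{iy}$ and $\tau$, and put
\[ \mathcal E_v=\{s:\ 2(s+\mu_k+\mu'_l)\in\Z\text{ for some }k,l\}. \]
A generic unitary representation of $\GL_n(\R)$ is induced from characters and discrete series whose exponents have absolute value less than $1/2$. So for each $k$ there is $k'$, possibly equal to $k$, with $\mu_k-\mu_{k'}\in\Z$ and $|\mathrm{Re}(\mu_k+\mu_{k'})|<1$. The same holds for $\mu'$. Consequently the factor of $\mathcal Z(s)$ at $v$ vanishes to order at least $4n^2$ at every point of $\mathcal E_v$ with $|\mathrm{Re}\,s|\le c+1$.

Let $s_0$ lie in this strip. By Proposition \ref{P:arch} in Appendix A, there is $\phi_\infty$, supported in $\Omega$ at each real place, for which $\mathcal Z(s)B_s(\phi'_\infty)/B_s(\phi_\infty)$ is holomorphic at $s_0$. By \eqref{E:ratio} and Proposition \ref{P:FE}, $\mathcal Z(s)M(s,\phi')$ and $\mathcal Z(s)M^\vee(s,\phi')$ continue to the same meromorphic function, and it is holomorphic for $|\mathrm{Re}\,s|\le c+1$.

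This function decreases rapidly on $\mathrm{Re}\,s=\pm c$. By \eqref{E:ratio}, it is a quotient of two bounded holomorphic functions on every vertical strip, however wide. So the Phragm\'en--Lindel\"of principle applies on $|\mathrm{Re}\,s|\le c$, and we may move the contour from $c$ to $-c$. Thus the two sums in \eqref{E:spec} agree term by term for $\mathcal Z\phi'$, and Corollary \ref{C:geom} concludes the proof.
\end{proof}

By linearity and continuity, the proposition also holds when $\phi'_\infty$ is not a pure tensor.

\section{\bf Changing the Signature}\label{S:sig}

We now prove Theorem \ref{T:sig}. Let $K/F$ be a field extension of degree $n\ge2$, and assume the theorem in all smaller degrees.

\subsection{\bf Choice of a generator}
Let $P_n\in\Q[T]$ be the polynomial of the point $z_n$ of \S\ref{SS:hankel}. Choose distinct places $v_1,v_2,v_3$, of large residue characteristic, which split completely in $K$ and in the splitting field of $P_n$. Let $S$ be the set of places of $K$ above them. By weak approximation, $K$ has a generator $\alpha$ whose polynomial $P$ satisfies:
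\begin{itemize}
\item $P\equiv P_n$ at $v_1$;
\item the polynomial of $\alpha^{-1}$ is congruent to $P_n$ at $v_2$;
\item $P\equiv(T-1)^n$ at $v_3$.
\end{itemize}

For adapted $\phi$, the component $W_S$ of $W_{\phi,P}$ at $S$ is then nonzero. At $v_1$ and $v_2$ this follows from \eqref{E:nonzero}. At $v_3$, take an integral point $z$ over $P$ which is regular modulo $\varpi$. Then $zx$ is integral only for $x\in G(\OO)^2$, so the orthogonality relations show that $O(\phi_{v_3},z)$ is a nonzero multiple of $\theta(A_1)$. The reduction of $A_1$ is regular unipotent, and hence $\theta(A_1)=(-1)^{n-1}$.

\subsection{\bf Isolating the field}
Let $\iota$ run over the embeddings $K\to\C$. Let $e_\iota,h_\iota,f_\iota$ be the matrices $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ in the factor of $\mathfrak{gl}_2(K_\infty)\otimes_\R\C$ indexed by $\iota$. In the Kirillov model:
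\begin{itemize}
\item $e_\iota$ is multiplication by a constant times $\iota(\xi)$;
\item $h_\iota$ is the Euler operator in $\iota(\xi)$;
\item $f_\iota$ is $\iota(\xi)^{-1}$ times a quadratic polynomial in $h_\iota$.
\end{itemize}

\begin{prop}\label{P:Q}
There is a polynomial $Q$ in the $h_\iota$, whose top homogeneous part does not vanish at $(1,\dots,1)$, such that $D(QW)=0$ for all $W\in W_S\otimes\pi_K^S$.
\end{prop}

\begin{proof}
By Lemma \ref{L:weil}, every finite part $W_f$ with component $W_S$ at $S$ comes from a linear combination of adapted functions. Fix one. The polynomials which it allows have bounded denominators. So if $\phi_\infty$ is supported over a small enough neighborhood of $P$, only the term $P$ occurs in Proposition \ref{P:torsion}.

Over this neighborhood we use coordinates $(\alpha',\xi)\in K_\infty^\times\times K_\infty^\times$ on $B_n(F_\infty)$, with $\alpha'$ near $\alpha$. The orbital integral $O(\phi_\infty)$ can be any compactly supported smooth function of $(\alpha',\xi)$. Since $\mathcal Z$ is algebraic and invariant,
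\[ O(\mathcal Z\phi_\infty)=\sum_\beta\mathcal Z_\beta\,\partial_{\alpha'}^\beta\,O(\phi_\infty)\quad\text{at }\alpha'=\alpha,\qquad\mathcal Z_\beta=\sum_\gamma\xi^\gamma Q_{\beta,\gamma}(h), \]
where the $\xi^\gamma$ are Laurent monomials in the $\iota(\xi)$ and the $Q_{\beta,\gamma}$ are polynomials. The jets in $\alpha'$ can be chosen freely. Hence
\[ D(\mathcal Z_\beta\varphi\otimes W_f)=0\quad\text{for all }\beta\text{ and all }\varphi\in C_c^\infty(K_\infty^\times). \]
The functional $D$ is invariant under $d(u)$ for $u\in K^\times$, and those $u$ which fix $W_S$ are Zariski dense in $\prod_\iota\C^\times$. So the monomials $\xi^\gamma$ can be separated, and $D(Q_{\beta,0}\varphi\otimes W_f)=0$.

To choose $\beta$, we compute the principal symbol of $\mathcal Z$. After complexifying, we may work over each real place of $F$ at a point with $g_2=1$ and $g_1=\diag(\alpha_k)$. Pull back the covector
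\[ \sum_k\big(p_k\,d\alpha_k/\alpha_k+h_k\,d\xi_k/\xi_k\big). \]
Its components along $g_1$ and $g_2$ are matrices with diagonals $(p_k)$ and $(h_k-p_k)$, and their other entries do not depend on $p$. As $p\to\infty$ in a generic direction, their eigenvalues are $p_k+o(1)$ and $h_k-p_k+o(1)$. A factor of \eqref{E:Z} therefore grows linearly with $p$ unless $\{k,k'\}=\{l,l'\}$, in which case it tends to $h_k+h_{k'}$.

So the part of the symbol of highest degree in $p$ is a nonzero polynomial in $p$ times a product of forms $h_\iota+h_{\iota'}$. Take for $\beta$ a monomial occurring in that polynomial. The top part of $Q_{\beta,0}$ is then a nonzero multiple of this product.

It remains to pass from $C_c^\infty(K_\infty^\times)$ to all of $\pi_{K,\infty}$. The functional $D\circ Q_{\beta,0}$ is continuous for a Sobolev norm on $\pi_{K,\infty}\subset L^2(K_\infty^\times)$ whose order does not depend on $W_f$. For $m$ large, every vector divisible by $\prod_\iota e_\iota^m$ is a limit, in this norm, of its truncations to compact subsets of $K_\infty^\times$. Since $e_\iota^mf_\iota^m$ acts as a polynomial of degree $2m$ in $h_\iota$, we may take $Q=Q_{\beta,0}\prod_\iota e_\iota^mf_\iota^m$.
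\end{proof}

\subsection{\bf Proof of Theorem \ref{T:sig}}
The representation $\pi_K$ is tempered at every place. By Proposition \ref{P:Q} and Proposition \ref{P:converse} in Appendix B, it agrees with an automorphic representation outside $S$ and one further finite place of our choice. Repeat the argument with a disjoint set of places. By the classification theorem of Jacquet--Shalika \cite{JS}, the two automorphic representations so obtained are either the same cuspidal representation, or constituents of the representation induced from the same pair of Hecke characters. In the second case the characters are unitary, by temperedness, and the induced representation is irreducible. In either case both representations equal $\pi_K$. \qed

\section{\bf Proof of the Main Theorem}\label{S:main}

\subsection{\bf Results of Dieulefait and Pilloni--Stroh}
We use the following two theorems. In both, the agreement of local components at all places follows from the usual local-global compatibility.
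\begin{itemize}
\item \cite[Theorem 1.2]{Di} Let $f$ be a classical newform of weight at least $2$ and $K$ any totally real field. The restrictions to $G_K$ of the Galois representations of $f$ are those of a Hilbert newform over $K$.
\item \cite{PS} An irreducible totally odd two-dimensional Artin representation of a totally real field corresponds to a Hilbert cusp form of weight $1$.
\end{itemize}

\subsection{\bf An auxiliary representation}
Enlarge $M$ so that it is Galois over $\Q$ and contains the splitting field of $\rho$. We write $\PP\rho$ for the projective representation attached to $\rho$.

\begin{lemma}\label{L:seed}
After conjugating $\rho$, there exist a representation $\rho_0$ of $G_\Q$ and a finite nonabelian simple group $\Gamma\subset\PGL_2$ such that
\[ \PP\rho(G_E)\subset\Gamma=\PP\rho_0(G_E)=\PP\rho_0(G_M), \]
in each of the following situations:
\begin{itemize}
\item[(a)] $\rho$ is icosahedral; here $\rho_0$ is an odd icosahedral Artin representation.
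\item[(b)] $\rho$ is as in case (b); here $\rho_0$ is the reduction of a $p$-adic representation attached to a newform $f$ of weight $2$ without complex multiplication, which is supercuspidal at one prime and unramified at all others.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There are infinitely many $A_5$-extensions of $\Q$ which are not totally real. For example, apply Hilbert irreducibility, with a condition at the real place, to the generic $A_5$-extension \cite{Ma}. Choose one which is not contained in $M$, and lift the resulting projective representation to $\GL_2(\C)$ by Tate's theorem.

(b) Choose a multiple $r$ of $4$ such that $\PP\rho(G_E)\subset\PSL_2(\FF_{p^r})$ and $p^r>[M:\Q]$. By Zsigmondy's theorem there is a prime $l$ modulo which $p$ has order $2r$. In particular $l>5$. Let $q$ be a prime with $q\equiv1\bmod 8p$ and $q\equiv-1\bmod l$, and let $\varepsilon$ be a character of $\FF_{q^2}^\times$ of order $l$.

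Consider the definite quaternion algebra of discriminant $q$. The unit groups of its maximal orders have order dividing $24$, so $\varepsilon$ is trivial on them. There are therefore nonzero automorphic forms on this algebra which are trivial at infinity, unramified outside $q$ and of type $\varepsilon$ at $q$. The Jacquet--Langlands correspondence gives a newform $f$ of weight $2$ and level $q^2$, supercuspidal at $q$, with inertial type $\varepsilon\oplus\varepsilon^{-1}$.

Let $\rho_0$ be a mod $p$ representation attached to $f$. It is irreducible on the decomposition group at $q$, and the projective image of inertia there has order $l$. A quadratic character factoring through $\PP\rho_0$ is thus unramified outside $p$, and so it is trivial on the decomposition group at $q$. Hence $\PP\rho_0$ is not dihedral, and $f$ has no complex multiplication. By Dickson's classification, after conjugation,
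\[ \Gamma:=\PSL_2(\FF_{p^t})\subset\PP\rho_0(G_\Q)\subset\PGL_2(\FF_{p^t}) \]
for some $t$. Since $l$ divides $p^{2t}-1$, we have $r\mid t$.

Let $\eta$ be the character $G_\Q\to\PGL_2(\FF_{p^t})/\Gamma$, which is unramified outside $p$. It is trivial if $p=2$, and it is trivial on $G_E$ if $p=3$. Let $p\geq5$. As $f$ has weight $2$ and level prime to $p$, the projective image of inertia at $p$ is an extension of a cyclic group of order $p\pm1$ by a $p$-group. Since $p\pm1>2$ and $2(p^2-1)$ divides $p^t-1$, such a group lies in $\Gamma$. So $\eta$ is unramified everywhere, hence trivial.

Finally, $\PP\rho_0(G_M)$ is a normal subgroup of $\Gamma$ of index at most $[M:\Q]<|\Gamma|$. It is therefore equal to $\Gamma$.
\end{proof}

\subsection{\bf Conclusion}
If $\rho$ is complex with solvable image, we take $E'=E$ and apply \cite{La,Tu}. Otherwise let $\rho_0$ and $\Gamma$ be given by Lemma \ref{L:seed}.

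The local L-parameters of $\rho_0$ in case (a), and of $f$ in case (b), have finite image on inertia and no monodromy. By \cite[Lemma 4.1.2]{CHT}, there is a totally real solvable Galois extension $F/\Q$, linearly disjoint from $M$, over which they all become unramified. Let $\pi$ be the corresponding unitary cuspidal representation of $\GL_2(\A_F)$. It is tempered at all finite places.

By the two theorems recalled above, $\pi_K$ is automorphic for every totally real $K\supset F$. In case (a), note that $\rho_0$ stays irreducible on $G_K$, because the conjugates of complex conjugation generate $A_5$. Theorem \ref{T:sig} now shows that $\pi_K$ is automorphic for every finite extension $K/F$.

Define $E'$ by
\[ G_{E'}=\{g\in G_{EF}:\ \PP\rho(g)=\PP\rho_0(g)\}. \]
Since $\Gamma$ is simple and $F/\Q$ is solvable, $\PP\rho_0(G_{MF})=\Gamma$. As $\rho$ is trivial on $G_{MF}$, every coset of $G_{MF}$ in $G_{EF}$ meets $G_{E'}$. So $G_{E'}$ surjects onto $\Gal(MF/EF)=\Gal(M/E)$, which proves (i).

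On $G_{E'}$ we have $\rho=\rho_0\otimes\mu$ for a character $\mu$ of finite order. Put $\Pi=\pi_{E'}\otimes\mu$, where in case (b) we replace $\mu$ by its Teichm\"uller lift. Then (ii), (iii) and (iv) hold by construction.

It remains to see that $\Pi$ is cuspidal. Otherwise it is induced from two Hecke characters. Their archimedean components show that they have finite order in case (a), and that they are algebraic up to the twist $|\cdot|^{1/2}$ in case (b). By the Chebotarev density theorem, the Artin or $p$-adic representation attached to $\Pi$ is then reducible. In case (a) this contradicts (i). In case (b) it contradicts Ribet's theorem \cite{Ri} that the $p$-adic representations of a newform of weight $2$ without complex multiplication are irreducible on every open subgroup. \qed

\section{\bf Appendix A: A Nonvanishing Result}

Let $G=\GL_n(\R)$, with upper triangular subgroup $B$. Let $\sigma$ and $\tau$ be irreducible generic unitary representations, with infinitesimal characters $(\mu_k)$ and $(\mu'_l)$. Let $Z_{j,s}$ be the local Rankin--Selberg functional on $\sigma\hat\otimes\tau\hat\otimes\mathcal S(\R^n)$ formed with $\nu_j|\cdot|^s$. The distribution of \S\ref{S:spec} is
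\[ B_s(\phi)=(Z_{1,s}\otimes Z_{2,s})\big(T_\sigma(f_1)\otimes T_\tau(f_2|\det|^s)\otimes\Phi_1\otimes\Phi_2\big). \]
Let $\mathcal E$ be the set of $s$ such that $2(s+\mu_k+\mu'_l)\in\Z$ for some $k,l$.

\begin{prop}\label{P:arch}
The poles of $B_s(\phi)$ lie in $\mathcal E$ and have order at most $2n^2$. For each $s_0\in\C$ there is a test function $\phi$, with compact support in $\Omega$, such that
\[ \mathrm{ord}_{s=s_0}B_s(\phi)\le\begin{cases}0&\text{if }s_0\notin\mathcal E,\\ n^2&\text{if }s_0\in\mathcal E.\end{cases} \]
\end{prop}

The first assertion holds because $Z_{j,s}$ is a holomorphic multiple of $L(s+\frac12,\sigma\times\tau\chi_j)$ \cite{Ja1}. For the second, we let the support of $\phi$ go to infinity. Call a diagonal matrix $a$ \emph{deep} if all the ratios $|a_k/a_{k+1}|$ are large.

\begin{lemma}\label{L:deep}
There are nonzero distribution vectors $\eta_1,\eta_2$ of $\sigma$, both eigenvectors for $B$, with the following property. If a smooth vector of $\sigma^\vee\hat\otimes\sigma^\vee$ annihilates $(\sigma(a)\otimes1)\delta_\sigma$ for all sufficiently deep $a$, then it annihilates $\eta_1\otimes\eta_2$.
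\end{lemma}

\begin{proof}
For a smooth vector $T$, the function $m_T(g)=\langle(\sigma(g)\otimes1)\delta_\sigma,T\rangle$ is a smooth matrix coefficient of $\sigma$. Let $V_0$ be the space of those $T$ for which $m_T(a)=0$ for all sufficiently deep $a$. It is stable under the diagonal torus of $G\times G$.

Along a regular dominant ray, $m_T$ has an asymptotic expansion whose coefficients are continuous in $T$ \cite[\S15.2]{Wa}. For a generic ray these coefficients are not all zero, because the expansion converges for vectors finite under the maximal compact subgroup. A coefficient belonging to a leading exponent vanishes on $V_0$. It is also invariant under $N\times N$. Indeed, applying a root vector for a positive root $\beta$, in either variable, changes $m_T(a)$ into $a^{-\beta}m_{T'}(a)$ for another vector $T'$.

The $N\times N$-invariant continuous functionals vanishing on $V_0$ thus form a nonzero space. It is finite-dimensional and stable under the diagonal torus, so it contains an eigenvector for $B\times B$. A distribution vector of $\sigma$ with a given eigencharacter for $B$ is the same as a map from a given principal series to $\sigma$. That principal series has only one Whittaker functional up to scalars, so such maps form a space of dimension at most one. Our eigenvector is therefore a pure tensor.
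\end{proof}

\begin{proof}[Proof of Proposition \ref{P:arch}]
Let $\zeta_1,\zeta_2$ be the vectors given by the lemma for $\tau$. Take $\varphi_1,\varphi_2\in C_c^\infty(G)$ supported near $1$, and $\varphi_1',\varphi_2'$ supported near the long Weyl element $w_0$. Take $\Phi_1,\Phi_2$ supported near $(1,\dots,1)$. For deep $a$ and $a'$, let $f_1$ be the image of $\varphi_1\otimes\varphi_2$ under $(x_1,x_2)\mapsto x_1ax_2^\top$. Define $f_2$ in the same way from $\varphi'_j$ and $a'$. Then
\[ T_\sigma(f_1)=(\sigma(\varphi_1)\otimes\sigma(\varphi_2))(\sigma(a)\otimes1)\delta_\sigma, \]
and similarly for $T_\tau(f_2)$.

On the support of $\phi$, each $A_j$ lies in $UaUa''U$, where $U$ is a small neighborhood of $1$ and $a''=w_0a'^{-1}w_0$ is deep. Such a matrix contracts a small neighborhood of the standard flag into itself, and its inverse does the same for the opposite flag. So it has distinct real eigenvalues, and its eigenlines are close to the coordinate axes. Hence $\phi$ is supported in $\Omega$.

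Suppose that $B_s$ vanishes to order greater than $m$ at $s_0$ on all test functions supported in $\Omega$. Multiplying $f_2$ by $|\det|^{-s}$ does not change its support, so we may drop the factor $|\det|^s$ from the formula for $B_s$. Apply Lemma \ref{L:deep} to each Laurent coefficient, first in $a$ and then in $a'$. We find that
\begin{equation}\label{E:prod}
\prod_{j=1,2}Z_{j,s}\big(\sigma(\varphi_j)\eta_j,\ \tau(\varphi_j')\zeta_j,\ \Phi_j\big)
\end{equation}
vanishes to order greater than $m$ at $s_0$.

The vectors $\sigma(\varphi_j)\eta_j$ and $\tau(\varphi'_j)\zeta_j$ are the images of arbitrary sections of principal series, supported near the standard flag and near the opposite flag respectively. The Whittaker functionals pull back to nonzero multiples of the Jacquet integrals. The two flags and the vector $(1,\dots,1)$ form a point of the open $G$-orbit, on which $G$ acts freely.

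By a theorem of Li--Liu--Su--Sun \cite{LLSS}, the integral of such data over the open orbit equals, up to a nonzero constant, the Rankin--Selberg integral multiplied by
\[ \prod_{k+l\le n}\gamma(s+\tfrac12,\ \varrho_k\varrho'_l\chi_j,\ \psi), \]
where $\varrho_k$ and $\varrho'_l$ are the inducing characters. Our data have compact support in the open orbit. The integral over that orbit is therefore entire, and it can be made nonzero at $s_0$. The zeros and poles of each Tate factor are simple and lie in $\mathcal E$. So we can arrange that \eqref{E:prod} has order $0$ at $s_0$ if $s_0\notin\mathcal E$, and order at most $n(n-1)$ otherwise.
\end{proof}

\section{\bf Appendix B: A Converse Theorem with Poles}

Let $K$ be any number field. Let $\Pi$ be an irreducible admissible representation of $\GL_2(\A_K)$, tempered at every place, with central character trivial on $K^\times$. Define $\lambda,\lambda',D$ by \eqref{E:D}. Then $\lambda$ is invariant under the upper triangular subgroup of $\GL_2(K)$, and $\lambda'$ is invariant under the lower one. Let $S$ be a finite set of finite places and let $W_S\in\Pi_S$ be nonzero.

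\begin{prop}\label{P:converse}
Let $Q$ be a polynomial in the $h_\iota$ whose top homogeneous part $Q_0$ satisfies $Q_0(1,\dots,1)\ne0$. Suppose that $D(QW)=0$ for all $W\in V:=W_S\otimes\Pi^S$. Then, for any finite place $w_0\notin S$, the representation $\Pi$ agrees outside $S\cup\{w_0\}$ with an automorphic representation.
\end{prop}

Let $\Gamma$ be the intersection of $\GL_2(K)$ with a principal congruence subgroup of $\GL_2(K_S)$ fixing $W_S$. It preserves $V$. Let $V_c\subset V$ consist of the vectors whose archimedean Kirillov functions have compact support in $K_\infty^\times$. Write $n(b)$ and $\bar n(c)$ for the upper and lower unipotent matrices. For $0<y\le1$, regard $d(y)$ as an element of $\GL_2(K_\infty)$.

For fixed $g$ and $W$, both $\lambda(g\,d(y)W)$ and $\lambda'(g\,d(y)W)$ are $O(y^{-A})$, with $A$ independent of $g$ and $W$. We shall improve this bound by iteration. A function is \emph{negligible} if it is $O(y^m)$ for every $m$.

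\begin{lemma}\label{L:B1}
If $W\in V_c$ and $\bar n(c)\in\Gamma$, then $\lambda(\bar n(c)d(y)W)-\lambda(d(y)W)$ is negligible.
\end{lemma}

\begin{proof}
Let $n(b)\in\Gamma$ and $c'=c/(1+bc)$. The matrix $\bar n(c)n(b)\bar n(-c')$ is upper triangular. Hence, for every vector $W'$,
\[ \lambda(\bar n(c)W')-\lambda(W')=D(\bar n(c')n(-b)W')-D(n(-b)W'). \]
It suffices to choose $b$ so that $D(g\,d(y)W)$ is negligible for $g=n(-b)$ and for $g=\bar n(c')n(-b)$.

The upper right entry of $g^{-1}\diag(1,0)g$ is $\beta=-b$ in the first case and $\beta=-b/(1+bc)$ in the second. If $k=\deg Q$, it follows that
\[ Q\,g\,d(y)=y^{-k}\,g\,d(y)\Big(Q_0\big(\iota(\beta)e_\iota\big)+\sum_{m=1}^{2k}y^mX_m\Big) \]
with $X_m$ in the enveloping algebra. In the Kirillov model, the leading term is multiplication by a polynomial function of $\xi$. The allowed values of $b$ are Zariski dense in $\prod_\iota\C$. After a partition of unity, we may therefore choose $b$ so that, for both values of $\beta$, this function has no zero on the support of $W$.

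Let $W_1$ be the quotient of $W$ by this function. Then $D(Q\,g\,d(y)W_1)=0$ gives
\[ D(g\,d(y)W)=-\sum_{m\geq1}y^mD(g\,d(y)X_mW_1). \]
The supports of the vectors $X_mW_1$ are contained in that of $W$, so the argument can be repeated indefinitely.
\end{proof}

Let $\Pi_{w_0}(N)$ and $\Pi_{w_0}(\bar N)$ be the kernels of the maps to the two Jacquet modules. Both have finite codimension.

\begin{lemma}\label{L:B2}
If $W\in V_c$ has its component at $w_0$ in $\Pi_{w_0}(\bar N)$, then $\lambda(d(y)W)$ is negligible.
\end{lemma}

\begin{proof}
The average of $W$ over some compact open subgroup of $\bar N(K_{w_0})$ is zero. By strong approximation there are $\bar n(c_1),\dots,\bar n(c_r)\in\Gamma$ whose finite components satisfy $\sum_i\bar n(c_i)_fW=0$. Put $W_i=\bar n(c_i)_fW$. By Lemma \ref{L:B1}, up to a negligible function,
\[ r\,\lambda(d(y)W)=\sum_i\lambda\big(d(y)\,\bar n(yc_i)_\infty W_i\big). \]
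Expand $\bar n(yc_i)_\infty W_i$ by Taylor's formula in $y$. The terms of order zero cancel. Apart from a remainder of arbitrarily high order, every other term has the form $y^m\lambda(d(y)W')$ with $m\ge1$, where $W'$ again satisfies the hypotheses of the lemma. Iteration gives the result.
\end{proof}

These estimates are uniform when $W$ is replaced by $d(t)W$, for $t$ in a compact set of ideles trivial at $S$ and at $w_0$.

\begin{proof}[Proof of Proposition \ref{P:converse}]
Fix a nonzero vector in $\Pi_{w_0}(N)\cap\Pi_{w_0}(\bar N)$. Put $S'=S\cup\{w_0\}$, and let $W_{S'}$ be the product of this vector with $W_S$. Let $W=W_\infty\otimes W_f\in W_{S'}\otimes\Pi^{S'}$. For a unitary Hecke character $\mu$, define
\[ I(s)=\int_{K^\times\backslash\A_K^\times}\lambda(d(t)W)\,\mu(t)|t|^s\,d^\times t\qquad(\mathrm{Re}\,s\gg0), \]
and define $I'(s)$ in the same way from $\lambda'$, for $\mathrm{Re}\,s\ll0$. By weak approximation, every idele class has a representative $t$ such that $d(t)$ fixes $W_{S'}$.

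We have $I(s)=I_\infty(s)I_f(s)$. If $W\in V_c$, then $I(s)$ is entire by Lemma \ref{L:B2}, and $I_\infty$ can be made nonzero at any given point. So $I_f$ is entire. For arbitrary $W_\infty$, temperedness then shows that $I(s)$ is holomorphic for $\mathrm{Re}\,s>-1/2$. The vectors $\ww W$ satisfy hypotheses of the same form, because $D\circ\ww=-D$ and conjugation by $\ww$ changes $h_\iota$ into a constant minus $h_\iota$. Hence $I'(s)$ is holomorphic for $\mathrm{Re}\,s<1/2$.

On the other hand, the function $\lambda(d(t)QW)=\lambda'(d(t)QW)$ decreases rapidly as $|t|\to0$ and as $|t|\to\infty$. Its Mellin transform is entire and rapidly decreasing in vertical strips. It equals both $q(s)I(s)$ and $q(s)I'(s)$, where $q$ is a polynomial with leading coefficient $\pm Q_0(1,\dots,1)\neq0$. So $I=I'$, and this function is entire and rapidly decreasing in vertical strips. As $\mu$ is arbitrary, Mellin inversion gives
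\[ \lambda(W)=\lambda'(W)\qquad\text{for all }W\in W_{S'}\otimes\Pi^{S'}. \]

Let $\KK'\subset\GL_2(K_{S'})$ be a principal congruence subgroup fixing $W_{S'}$. The group $\Gamma'=\GL_2(K)\cap\KK'$ is generated by its upper and lower triangular elements. So the functions $g\mapsto\lambda(gW)$ on $\KK'\times\GL_2(\A_K^{S'})$ are invariant on the left under $\Gamma'$. By weak approximation they extend to $\GL_2(K)\backslash\GL_2(\A_K)$. They have moderate growth. They are not all zero, since their Fourier coefficients are values of $W$. This embeds $\Pi^{S'}$ in the space of automorphic forms.
\end{proof}

\end{document}
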